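\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ot}{O_{\mathrm t}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\br}{\mathbf r}
\newcommand{\bw}{\mathbf w}

\begin{document}

\title{Isolated invariant tori and the failure of the smooth closing lemma in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
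\maketitle

\begin{abstract}
We construct, for some finite $r$, a nonempty open set of $C^r$ diffeomorphisms of the two-dimensional torus, none of which has a periodic point. Hence the $C^\infty$ closing lemma is false, and Smale's tenth problem has a negative answer in the lowest possible dimension. We deduce that every manifold of dimension at least three carries a diffeomorphism with an attracting torus whose small smooth continuations contain no periodic point. The analogous statement holds for flows on $\T^3$ and on every manifold of dimension at least four. The open set surrounds a diffeomorphism which reproduces itself under renormalization and which cancels perturbations to first order.
\end{abstract}

\noindent\textit{2010 MSC:} 37C20, 37C25, 37E30, 37E20, 37B30

\section{Introduction}

This paper is concerned with the existence of periodic orbits in isolated invariant sets and in their continuations. For flows on surfaces the situation is rigid. Barge \cite{Barge} proved that an isolated invariant continuum without fixed points, other than the whole surface, is a limit cycle, or an annulus or M\"obius strip bounded by limit cycles. For surface diffeomorphisms and for flows in dimension three, recurrence can be aperiodic. The natural question is then whether periodic orbits reappear under continuation. The \emph{$C^r$ closing lemma} is the assertion that they do: every nonwandering point becomes periodic after an arbitrarily $C^r$-small perturbation. Its validity is the tenth problem in Smale's list \cite{Smale}.

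Our main result, Theorem~\ref{main}, states that \emph{for some finite $r$ there is a nonempty open subset of $\mathrm{Diff}^r(\T^2)$ whose elements have no periodic points}. Section~\ref{sec:words} shows how to approximate flows by short words in a few elementary diffeomorphisms. In Section~\ref{sec:code} we construct words whose value is insensitive, to first order and up to conjugacy, to errors in their letters (Proposition~\ref{code}). Section~\ref{sec:map} associates to a word $\bw$ a diffeomorphism $g$ whose renormalization is the value of $\bw$. In Section~\ref{sec:self} we find a word whose value is, with great accuracy, its own diffeomorphism. We show there that two steps of the linearized renormalization nearly annihilate every sufficiently smooth perturbation (Proposition~\ref{square}). Section~\ref{sec:ren} deduces that all maps near $g$ are infinitely renormalizable. Since renormalization lowers periods, these maps have no periodic points. Section~\ref{sec:app} gives the consequences for the closing lemma and for continuations of attractors.

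Pugh \cite{Pugh} proved the closing lemma for $r=1$. In higher regularity it is known on the circle, for partially hyperbolic diffeomorphisms with one-dimensional orientable center \cite{GanShi}, and for area-preserving diffeomorphisms of surfaces \cite{AsaokaIrie,CPZ,EH}. The classical negative results concern other settings. Guti\'errez \cite{Gutierrez} gave a $C^2$ counterexample for flows on a noncompact surface, and Herman \cite{Herman} gave one in which only Hamiltonian perturbations are allowed. We know of no published counterexample for diffeomorphisms of a closed manifold.

Several ideas are borrowed. Prescribing a renormalization by means of long products of flows goes back to Turaev \cite{Turaev} and, for renormalizations which meet every orbit, to Berger, Gourmelon and Helfter \cite{BGH}. Cancelling systematic errors by averaging over a finite group, also during a nontrivial operation, comes from quantum control \cite{ViolaKnill,KV}. The combination of self-simulation with error correction comes from G\'acs \cite{Gacs} and from Durand, Romashchenko and Shen \cite{DRS}. Lemma~\ref{tree} is a product formula of the type studied by Suzuki \cite{Suzuki}. All that we need of these ideas is proved below.

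We now fix the notation. Let $k$ be a large integer, let $B$ be a power of $2$ which tends to infinity while $k$ stays fixed, and put $\ell=\log B$. Constants $C$ do not depend on $B$. Constants $C_0$ depend on neither $B$ nor $k$. Both may change from line to line. Fix a prime $K\in[B^{15},2B^{15}]$. Points of $\T^2=\R^2/\Z^2$ are written $(\theta,y)$. Unless otherwise stated, vectors and derivatives are measured in the coordinates
\[
z=(x,y),\qquad x=K\theta .
\]
For a diffeomorphism $F$ and a vector field $e$ we write $F^*e=(DF)^{-1}e\circ F$.

We write $u=\Ot(b)$ if for every $c$ there is $C$ such that
\[
\|D^su\|_\infty\le b\,\ell^{C(s+1)}\qquad(0\le s\le c\ell),
\]
uniformly in all the choices involved. We call $u$ \emph{tame} if $u=\Ot(1)$, and \emph{negligible} if $u=\Ot(B^{C_0-k})$. A diffeomorphism is tame if it is a translation composed with $\id+\Ot(1)$, and its derivative and the inverse of its derivative are bounded. The sign $\approx$ denotes equality up to a negligible term. We also use these notions with respect to other variables. Cut-off functions are taken in the Gevrey class $\|\beta^{(s)}\|_\infty\le C^{s+1}s!^2$, so they are tame.

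For an integer $r$, the norm
\[
\|u\|_\rho=\sup_z\sum_{s=0}^r\frac{\rho^s}{s!}\|D^su(z)\|
\]
is submultiplicative, and Fa\`a di Bruno's formula gives
\begin{equation}\label{comp}
\|u\circ F\|_\rho\le\|u\|_{\rho'}\quad\text{if}\quad
\sup_z\sum_{s=1}^r\frac{\rho^s}{s!}\|D^sF(z)\|\le\rho'.
\end{equation}
Since $s!\le(c\ell)^s$ for $s\le c\ell$, tame bounds amount to bounds for these norms with $\rho=\ell^{-C}$. The usual majorant arguments for analytic functions therefore give (T1) and (T2) below, and integration by parts gives (T3).
\begin{enumerate}
\item[(T1)] Tameness survives a bounded number of products, derivatives, compositions and inversions of tame diffeomorphisms. A tame field with bounded first derivative has a tame flow for bounded times.
\item[(T2)] A composition of maps $\id+\Ot(b_i)$ with $\sum b_i\le\exp(-\ell^{1/2})$ is $\id+\Ot(\sum b_i)$. In particular, if a product of $B^{C_0}$ maps has tame partial products, then negligible changes in the factors change the partial products negligibly.
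\item[(T3)] A tame periodic function differs negligibly from the part of its Fourier series with frequencies at most $\ell^C$.
\end{enumerate}

In the last section we use the following result \cite[Theorem 4.1]{HPS}.

\begin{theorem}[Hirsch, Pugh and Shub]\label{hps}
Let $\Lambda$ be a compact invariant $C^r$ submanifold of a $C^r$ diffeomorphism or flow. Suppose that $\Lambda$ is $r$-normally hyperbolic with contracting normal bundle. Then $\Lambda$ has an isolating neighborhood in which the maximal invariant set of every sufficiently $C^r$-close system is a $C^r$ submanifold, and this submanifold tends to $\Lambda$ in the $C^r$ topology with the perturbation.
\end{theorem}

\section{Words of flows}\label{sec:words}

In this section we introduce the elementary diffeomorphisms and show that they generate flows efficiently. For $\nu=(\xi,m)\in K^{-1}\Z\times\Z$ put
\[
\phi_\nu=e^{2\pi i(\xi x+my)},\qquad E_\xi=\phi_{(\xi,1)}\partial_y,\qquad H=\phi_{(0,1)}\partial_x .
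\]
A complex field stands for the pair of its real and imaginary parts. With $\lb\cdot,\cdot\rb=(2\pi i)^{-1}[\cdot,\cdot]$ we have, for constant vectors $U,U'$,
\begin{equation}\label{bracket}
\lb U\phi_\nu,U'\phi_{\nu'}\rb=\big((U\cdot\nu')U'-(U'\cdot\nu)U\big)\phi_{\nu+\nu'} .
\end{equation}

\begin{definition}
A \emph{letter of twist} $\xi\in[0,1]\cap K^{-1}\Z$ is a map $\exp(tY)$, where $|t|\le1$ and $Y$ is the real or imaginary part of $E_\xi$. The corresponding maps for $H$, and all translations of $\T^2$, are also letters of twist $0$. A \emph{word} $s_{n-1}\cdots s_0$ has \emph{prefixes} $F_i=s_{i-1}\circ\dots\circ s_0$ and \emph{value} $F_n$. It \emph{realizes} $f$ if $F_n\approx f$, and it is \emph{short} if $n\le B^{o(1)}$.
\end{definition}

By a \emph{tree} we mean a rooted tree of depth $O(\log\ell)$ whose nodes are tame vector fields, with the following properties. The root has bounded first derivative. Each inner node is either the bracket of its two children, or a linear combination of its children in which the number of terms and the coefficients are at most $\exp(\ell^{1/2})$.

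\begin{lemma}\label{tree}
Let $Y$ be the root of a tree and let $|t|\le1$. There is a product of $B^{o(1)}$ flows of leaves, with times in $[-1,1]$, which is $\approx\exp(tY)$. Its pattern depends only on $t$ and on the shape and coefficients of the tree. Every partial product is $\approx J\circ\exp(t'Y)$, where $|t'|\le1$ and $J$ is a composition of flows of nodes of total time at most $\exp(-\ell^{2/3})$.
\end{lemma}

\begin{proof}
Let $X$ be an inner node. The product of the flows of its children, or their group commutator, has the formal expansion $F(t)=\exp(t^dX+O(t^{d+1}))$, with $d=1$ or $d=2$ respectively. If $F(t)=\exp(t^dX+t^jX'+O(t^{j+1}))$ with $j>d$, then
\[
F(t/2)^{2^j}F(t)^{-1}=\exp\big((2^{j-d}-1)t^dX+O(t^{j+1})\big).
\]
Rescaling $t$ and iterating, we get a product of $\exp(O(\ell^{1/2}))$ flows of children which agrees with $\exp(t^dX)$ to order $n=\lceil\ell^{1/4}\rceil$.

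By (T2) this product is tame in $(t/t_0,z)$ for $|t|\le t_0=\exp(-C\ell^{1/2})$. For $|t|\le\varepsilon=\exp(-\ell^{4/5})$, Taylor's formula bounds the discrepancy by $\Ot((C\varepsilon/t_0)^n)$. This is smaller than every power of $B$. Repeating the product or its inverse at most $\varepsilon^{-2}+1$ times gives the flow of $X$ for any time in $[-1,1]$.

We substitute recursively. The number of factors is $\varepsilon^{-O(\log\ell)}=B^{o(1)}$. A partial product contains at most one unfinished formula of each depth, and each of these has total time at most $\varepsilon\exp(O(\ell^{1/2}))$. Now (T2) gives the remaining assertions.
\end{proof}

\begin{lemma}\label{modes}
Let $\Xi$ be a set of twists containing $0$ and some $\xi_*\ge1/4$. Suppose that $\xi$ is a sum of at most $\ell^C$ elements of $\pm\Xi$ and that $|m|\le\ell^C$. Then $\partial_x\phi_{(\xi,m)}$ and $\partial_y\phi_{(\xi,m)}$ are obtained from $H$ and the $E_{\xi'}$, $\xi'\in\Xi$, by brackets and linear combinations of depth $O(\log\ell)$. The coefficients are at most $\ell^C$, and only frequencies of the same kind occur.
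\end{lemma}

\begin{proof}
Let $\nu=(\xi,m)$ and $\nu'=(\xi',m')$. By \eqref{bracket},
\begin{equation}\label{move}
\lb\partial_y\phi_\nu,U\phi_{\nu'}\rb=\big(m'U-(U\cdot\nu)\partial_y\big)\phi_{\nu+\nu'},
\end{equation}
and the right side is an invertible function of $U$ if $m'\ne0$ and $m\ne m'$.

We start with both directions at the frequencies $(0,\pm1)$. Formula \eqref{move} gives both directions at $(-\xi_*,0)$, and then at $(-\xi_*,1)$. The brackets $\lb E_0,H\rb$ and $\lb E_{\xi_*},\partial_x\phi_{(-\xi_*,1)}\rb$ give both directions at $(0,2)$. A bounded number of further applications of \eqref{move} gives both directions at $(\xi,m)$ for all $\xi\in\pm\Xi$ and $|m|\le10$.

In general, split the sum which defines $\xi$ into halves. Write $m=m_1+m_2$ with $m_2\ne0$, $m_1\ne m_2$ and $|m_i|\le|m|/2+2$, and use induction.
\end{proof}

\section{Words which correct their own errors}\label{sec:code}

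Our aim in this section is to replace each letter by a word in which the errors of the letters cancel. We first specify the admissible errors.

Put $D=\exp((\log\ell)^2)$. Let $\cS$ be the set of sums of at most $\log\ell$ integers $n2^j$ with $|n|\le D$ and $0\le j\le\ell^3$. It has $\exp(O((\log\ell)^3))$ elements. Choose distinct primes $p_1,p_2\in[\exp(\ell^{1/3}),4\exp(\ell^{1/3})]$, and put
\[
q=p_1p_2,\qquad j_0=K\lfloor\sqrt{p_1}\rfloor,\qquad \tau(\theta,y)=(\theta+1/q,\ y+j_0/q).
\]
For an integer $0\le b<K$ let
\[
\Omega_b=\{(\kappa,m)\in\Z^2:\ \kappa\in b\cS+K\Z,\ |\kappa|\le DK,\ |m|\le D\}.
\]
We call $b$ \emph{good} if $\kappa+j_0m$ is prime to $q$ for every nonzero $(\kappa,m)\in\Omega_b$. Notice that $0$ is good.

Let $\Xi_b$ consist of $0$, $1$ and the fractional parts of $2^jb/K$ for $0\le j\le C\ell^2$. A field is \emph{$b$-sparse} if it is $\Ot(B^{C_0})$ and, up to a negligible term, each of its frequencies has the form $(\sum n_i\xi_i,m)$. Here the sum has boundedly many terms, $\xi_i\in\Xi_b$, and $|n_i|,|m|\le\ell^C$. A tame diffeomorphism is $b$-sparse if its displacement is, up to a constant, a tame periodic function of $y$ and of boundedly many phases $\xi_ix$ with $\xi_i\in\Xi_b$. By (T1) and (T3), sparse maps pull sparse fields back to sparse fields.

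Written as $e^{2\pi i(\kappa\theta+my)}$, the characters of a $b$-sparse field $e$ have $(\kappa,m)\in\Omega_b$. So, if $b$ is good and $\langle e\rangle$ is the mean of $e$,
\begin{equation}\label{avg}
\sum_{j=0}^{q-1}(\tau^j)^*e\approx q\langle e\rangle,\qquad
\sum_ja_j(\tau^j)^*e\approx\langle e\rangle .
\end{equation}
Here $\sum a_jX^j$ is the $q$-th cyclotomic polynomial. As $q$ is a product of two distinct primes, $\sum a_j=1$ and $|a_j|\le1$.

A \emph{label} is a letter which is declared either \emph{conditional} or \emph{permanent}. Permanent labels must have twist $0$ or $1$. A word in labels can be evaluated in two \emph{states}. In the state \emph{on}, every label acts as its letter. In the state \emph{off}, the conditional labels act as the identity.

An \emph{error assignment} gives a field $e_\lambda$ to every label $\lambda$. For conditional labels this field may depend on the state. If $\lambda$ acts as $s$, we replace $s$ by $s\circ(\id+\epsilon e_\lambda)$, where $\epsilon^2=0$. The value $F$ of a word $\bw=\lambda_{n-1}\cdots\lambda_0$ then becomes $F\circ(\id+\epsilon e(\bw))$, where
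\[
e(\bw)=\sum_iF_i^*e_{\lambda_i}.
\]
Conjugating all the letters by $\id+\epsilon u$ adds $u-s^*u$ to the error of a letter $s$, and adds $u-F^*u$ to the error of a word with value $F$.

The next lemma is the source of all cancellations.

\begin{lemma}\label{flip}
For each $\mu\in[-1,1]$ there is a diffeomorphism $h_\mu$ such that $\langle h_\mu^*c\rangle=\mu c$ for every constant field $c$. It is a composition of two flows of fields which are $1$-periodic in $x$ and $y$ and satisfy uniform Gevrey bounds.
\end{lemma}

\begin{proof}
For $f=h^{-1}$, the mean of $h^*c$ is $Mc$, where $M=\int_{[0,1]^2}Df\det Df$. Let $f$ be the identity outside two disjoint discs. In polar coordinates on these discs, let it be
\[
\varrho e^{i\vartheta}\mapsto R(\varrho)e^{i(\vartheta\pm\alpha(\varrho))},
\]
with opposite signs on the two discs. By symmetry $M$ is a real scalar. Each disc contributes the real part of $\pi\int e^{i\alpha}(R'+R/\varrho+iR\alpha')RR'\,d\varrho$. An integration by parts gives
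\[
M(R,\alpha)=M(R,0)+2\pi\int(\cos\alpha-1)P\,d\varrho,\qquad P=R^2R'/\varrho-RR'^2-R^2R''.
\]

Let $R$ be the time-one map of $n^{-1}\beta(\varrho)\sin(n\varrho)\partial_\varrho$, where $\beta$ is a bump function supported away from the center. As $n\to\infty$, the quantities $R'$, $1/R'$, $M(R,0)$ and $\int P$ stay bounded. On the other hand $\int|R''|\to\infty$, since $R'=e^{\pm\beta}$ at consecutive zeros of the sine. Hence $\int\max(P,0)\to\infty$. Fix a large $n$, and take $\alpha$ close in measure to $\pi$ times the indicator of $\{P>0\}$. Then $M<-1$. Scaling the radial field and $\alpha$ down to zero, we obtain every value in $[-1,1]$.
\end{proof}

By (T3) and Lemmas~\ref{tree} and~\ref{modes}, the maps $h_\mu^{\pm1}$ are realized by short words in permanent labels, with $0$-sparse prefixes up to negligible terms.

\begin{proposition}\label{code}
To each label $\lambda$ one can associate a nonempty short word $\cC(\lambda)$ with the following properties, valid whenever $\lambda$ has twist in $\Xi_b$ and $b$ is good.
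\begin{enumerate}
\item[a)] In each state, $\cC(\lambda)$ realizes the map $s$ by which $\lambda$ acts. Its twists lie in $\Xi_b$. Up to negligible terms its prefixes are $b$-sparse, and they are $0$-sparse in the state off. If $\lambda$ is permanent, so are all the labels of $\cC(\lambda)$.
\item[b)] For every $b$-sparse error assignment, and in each state,
\[
e(\cC(\lambda))\approx u-s^*u .
\]
The field $u$ is given by a linear function of the errors of the permanent labels, which does not depend on $\lambda$ or on the state. This function increases tame bounds by a factor $B^{o(1)}$ and preserves sparseness.
\end{enumerate}
\end{proposition}

\begin{proof}
We omit negligible terms. A \emph{relator} is a word whose value is the identity in both states. The errors of relators add under concatenation. The constructions below are nested a bounded number of times, and each involves boundedly many twists at any moment. Together with the description of partial products in Lemma~\ref{tree}, this will give the assertions about length and prefixes.

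\emph{Step 1: exact inverses.} We show that for every relator $\br$ there is a relator with error $-e(\br)$. Put $\Av(\br)=(\tau\br)^q$, with $\tau$ permanent. By \eqref{avg}, its error is the constant $q\langle e(\br)+e_\tau\rangle$. Let $h,h'$ be permanent words realizing $h_{-1}$ and its inverse. Let $c_0$ be the error of $\br_0=\Av(h'h)$.

If $\br$ has constant error $c$, then $\Av(h'\br h)$ has error $c_0-qc$, by Lemma~\ref{flip}. Therefore
\[
\br_1=\Av(h'\br_0h)\,\br_0^{\,q-2}
\]
has error $-c_0$, and $\Av(h'\br h)\,\br_1\,\br^{q-1}$ has error $-c$.

For a general relator $\br$, write $\Av(\br)=\br'\br$, where $\br'$ is a relator. Concatenating $\br'$ with the negative of $\Av(\br)$ just constructed gives the error $-e(\br)$.

It follows that every word $\bw$ has an inverse $\bw^{-1}$ such that $\bw^{-1}\bw$ has error zero. Indeed, take the reversed word in the inverse letters, and append the negative of the resulting relator. From now on all inverses are of this kind.

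\emph{Step 2: translations.} Solve $e_\tau-\langle e_\tau\rangle=u_1-\tau^*u_1$ frequency by frequency. This loses a factor $O(q)$. After conjugating all the letters by $\id-\epsilon u_1$, we may assume that $e_\tau$ is constant.

Let $s$ be the label of the translation by $t\in\T^2$, permanent or conditional, and let $e$ be its error. The relator $s^{-1}\tau^{-j}s\tau^j$ has error $(\tau^j)^*e-e$. By \eqref{avg}, the word
\[
T_t=s\prod_j(s^{-1}\tau^{-j}s\tau^j)^{a_j}
\]
has the same value as $s$ and a constant error $c(t)$.

If a relator $\br$ has constant error $c$, then $\prod_{j=0}^{q-1}\tau^{-j}h_\mu^{-1}\br h_\mu\tau^j$ has error $q\mu c$. So constant errors of relators can be multiplied by any number in $[-1,1]$. The relator $T_t^2T_{2t}^{-1}$ has error $2c(t)-c(2t)$. For $n=\lceil\ell^2\rceil$,
\[
c(t)-\sum_{j<n}2^{-j-1}\big(2c(2^jt)-c(2^{j+1}t)\big)=2^{-n}c(2^nt)
\]
is negligible. Thus every permanent or conditional translation is realized without error, in both states.

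\emph{Step 3: the other letters.} Call a field $Y+\epsilon Y'$ \emph{available} if its flow, error included, is realized by short words for all times in $[-1,1]$. Lemma~\ref{tree} applies to such fields, with a suitable multiple of $\epsilon$ as an extra variable. By Step 2, $\partial_x$ and $\partial_y$ are available. We realize them by conditional translations if $\lambda$ is conditional, and by permanent ones otherwise. Every field below is derived from these two by conjugations, brackets and linear combinations. For conditional $\lambda$ these fields therefore vanish in the state off, error included, and only the state on needs attention.

Conjugate $\partial_y$ by the letter $\exp(\operatorname{Re}E_\xi)$, taken permanent if $\xi\in\{0,1\}$ and conditional otherwise. The result has a nonzero component along $E_\xi$, of size independent of $\xi$. A linear combination of its conjugates by the powers of $\tau$, realized without error, isolates the frequency $(\xi,1)$. Treating $H$ in the same way, we obtain available fields
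\[
\tilde E_\xi=\big(\partial_y+\epsilon(\gamma_\xi\partial_x+\alpha_\xi\partial_y)\big)\phi_{(\xi,1)},\qquad
\tilde H=\big(\partial_x+\epsilon(\delta\partial_x+\delta'\partial_y)\big)\phi_{(0,1)} .
\]
The coefficients are complex-valued linear functions of the errors, and $\alpha_0,\alpha_1$ depend only on the permanent errors. Conjugation by a translation $\epsilon u_2$ changes $\alpha_\xi$ by $\pm2\pi i\,(\xi,1)\cdot u_2$, and it does not affect Step 2. We choose $u_2$ so that $\alpha_0$ and $\alpha_1$ become real. These two conjugations define $u$. It remains to remove the errors of $\tilde E_\xi$ and $\tilde H$.

Call a coefficient $\zeta$ \emph{removable} if $\epsilon\zeta U\phi_{(\xi,1)}$ is available for all bounded vectors $U$ and all $\xi\in\Xi_b$. We claim that the components of $w$ are removable if $\epsilon w\phi_\nu$ is available, where either $\nu=0$, or $\nu=(\xi',m)$ with $m\in\{1,2\}$ and $\xi'$ a sum of at most two twists.

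By Lemma~\ref{modes}, the modes needed below are available with some error, and this error disappears in a bracket with a multiple of $\epsilon$. By \eqref{move} we may pass invertibly to the frequency $0$. Brackets of a constant $w$ with $U\phi_{(0,1)}$ and $U\phi_{(1,1)}$ multiply these fields by $w_y$ and by $w_x+w_y$. Finally, \eqref{move} moves the results invertibly to any frequency $(\xi,1)$. This proves the claim.

By \eqref{bracket},
\[
\lb\tilde E_\xi,\tilde E_{\xi'}\rb=\epsilon\big((\gamma_{\xi'}-\gamma_\xi)\partial_x+(\xi'\gamma_\xi-\xi\gamma_{\xi'})\partial_y\big)\phi_{(\xi+\xi',2)} .
\]
Taking $\xi'\in\{0,1\}$ with $|\xi-\xi'|\ge1/2$, we see that $\gamma_\xi$ is removable. Modulo terms in the $\gamma$'s and their conjugates, we also have, for $j\in\{0,1\}$ and $2\xi-j\in[0,1]$,
\begin{align*}
\lb\tilde E_j,\overline{\tilde E_j}\rb+2\partial_y&=-4\epsilon\alpha_j\partial_y,\\
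\lb\tilde H,\overline{\tilde E_0}\rb+\partial_x&=-\epsilon\big((\delta+\alpha_0)\partial_x+2\delta'\partial_y\big),\\
\lb\lb\tilde E_\xi,\overline{\tilde E_j}\rb,\tilde E_\xi\rb+2\tilde E_{2\xi-j}&=2\epsilon(\alpha_{2\xi-j}-2\alpha_\xi-\alpha_j)E_{2\xi-j}.
\end{align*}
Hence $\alpha_0$, $\alpha_1$, $\delta$, $\delta'$ and $\alpha_{2\xi-j}-2\alpha_\xi$ are removable. If $\xi<1$ and $\xi_i$ is the fractional part of $2^i\xi$, then
\[
\alpha_\xi=\sum_{i<n}2^{-i-1}(2\alpha_{\xi_i}-\alpha_{\xi_{i+1}})+2^{-n}\alpha_{\xi_n},
\]
and the last term is negligible. The flows of multiples of $\epsilon$ commute. So the terms of this sum can be realized one after another, each by relators with boundedly many twists. Thus $\alpha_\xi$ is removable too, and $E_\xi$ and $H$ are available without error.
\end{proof}

The errors that we shall meet vary slowly along the word. They are handled by the $k$-th iterate $\cC^k$ of the substitution $\cC$, whose words are still short.

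\begin{corollary}\label{slow}
Let $\bw$ be a concatenation of at most $B^{C_0}$ blocks $\cC^k(\lambda)$, each evaluated in one of the two states, and suppose that its prefixes are tame. Suppose that a label $\lambda'$ at position $t$ has error $e_{\lambda'}(t)$, where
\[
\partial_t^ne_{\lambda'}=\Ot(B^{C_0-n+o(1)})\qquad(0\le n\le k).
\]
For permanent labels, assume that these functions are $0$-sparse, are the same in all blocks, and vanish near both ends of $\bw$. For conditional labels, assume that they are $b$-sparse, where $b$ is good and $\Xi_b$ contains the twist of the label $\lambda$ of the block. Then $e(\bw)$ is negligible.
\end{corollary}

\begin{proof}
Let $u(t)$ be the field of Proposition~\ref{code} for the errors frozen at time $t$. An innermost word $\cC(\lambda')$, with value $s$ and occupying the positions from $t$ to $t+n$, has error
\[
\approx u(t)-s^*u(t+n)+e'_{\lambda'}(t).
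\]
Here $e'_{\lambda'}(t)$ is a linear function of the differences $e_{\lambda''}(t+j)-e_{\lambda''}(t)$ with $j\le B^{o(1)}$. The terms in $u$ telescope in $e(\bw)$ and vanish at the ends.

We may therefore regard the innermost words as labels with errors $e'$. These errors satisfy the same hypotheses, with one derivative less and with bounds improved by a factor $B^{-1+o(1)}$. After $k$ such steps they are negligible.
\end{proof}

\section{The diffeomorphism associated to a word}\label{sec:map}

In this section we build a diffeomorphism whose orbits execute a given word while they go once around the $\theta$-circle. Let $\bw=s_{S-1}\cdots s_0$ have length $S\in[B^{12},4B^{12}]$, tame prefixes $F_i$ and value $W$. We extend the letters periodically, so that $F_i$ is defined for all $i\in\Z$.

The $i$-th \emph{slot} is the annulus $0\le\sigma\le1$, where $\sigma=S\theta-i$. A \emph{slot field} is a field which is $1/S$-periodic in $\theta$ and tame in $(\sigma,y)$. Put
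\[
N=SB^{20},\qquad Q_0=B^{17},\qquad \mathbb A=\R\times\T,\qquad \mathbb A'=\R^2/\Z(-1,Q_0).
\]
Let $T(\theta,y)=(\theta+1,y)$ on $\mathbb A$. On $\mathbb A'$ we use coordinates $(\theta',y')$, with $x'=K\theta'$, and the shift $\Theta(\theta',y')=(\theta',y'+1)$. Thus $\mathbb A'/\Theta=\T^2$. Fix a cut-off function $\chi$ which is $0$ for $\theta\le1/16$ and $1$ for $\theta\ge1/8$, and put $\chi_0(\theta)=\chi(\theta)-\chi(\theta-1)$.

\begin{proposition}\label{map}
There are a $C^\infty$ diffeomorphism $g$ of $\T^2$ isotopic to the identity, a lift $G$ to $\mathbb A$, and a diffeomorphism $\Phi:\mathbb A\to\mathbb A'$, with the following properties.
\begin{enumerate}
\item[a)] We have $g=\exp(V)\circ g'$, where $V$ is a slot field with bounded first derivative which does not depend on $\bw$. On a slot with letter $s$, the map $g'$ is given in the variables $(\sigma,y)$ by a map $G_s=\id+\Ot(B^{-1})$ which depends only on $s$. It is supported in $0.1\le\sigma\le0.9$, and $G_{\id}=\id$.
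\item[b)] We have $\Phi G=\Theta\Phi$, and $\Phi T^{-1}\Phi^{-1}$ is a lift of $W$. Over $-1\le\theta\le3$, the derivative of $\Phi^{-1}$ is tame and has norm $O(1/\ell)$, and $D\Phi\circ\Phi^{-1}=\Ot(B^{C_0})$.
\item[c)] For a field $v$ on $\T^2$ let
\[
\cL v=\sum_{n\in\Z}(\Theta^n)^*\Phi_*(\chi_0v).
\]
If $v=\Ot(B^{C_0})$, then $\cL v\approx\sum_{0\le i<5S/4}F_i^*e_i$. The field $e_i$ depends only on $y+\xi x$, where $\xi$ is the twist of $s_i$. It is obtained from the restriction of $\chi_0v$ to $-0.01\le\sigma\le1.01$ by a linear operator which depends only on $s_i$ and increases tame bounds by at most $B^{C_0}$.
\item[d)] If $v=e^{2\pi i\kappa\theta}U$, where $BS\le|\kappa|\le\ell^CK$ and $U=\Ot(B^{C_0})$ in the variables $(S\theta,y)$, then $\cL v$ is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a function $\chi_1(\sigma)\in[0,1]$, symmetric about $1/2$, which is $0$ on $[0,1/8]$ and $1$ on $[1/4,3/4]$, and whose graph is symmetric about the point $(3/16,1/2)$ over $[1/8,1/4]$. Choose $\chi_2(\sigma)\in[0,1]$ supported in $[0.3,0.7]$ and equal to $1$ on $[0.4,0.6]$. On a slot whose letter has twist $\xi$, put
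\[
Q=Q_0-K\xi\chi_1(\sigma),\qquad A=(Q_0/\ell)^{\chi_2(\sigma)} .
\]
Define a new circle coordinate $\eta$ by $\tan\pi y=A\tan\pi\eta$. In the coordinates $(\theta,\eta)$ put
\[
V_1=N^{-1}\partial_\theta,\qquad V_2=Q^{-1}(\partial_\eta+V_1),\qquad
\Phi_0=\Big(N\theta-\eta,\ Q_0\eta+N\int_0^\theta(Q-Q_0)\Big).
\]
Then $\Phi_0:\mathbb A\to\mathbb A'$ is a diffeomorphism, under which
\[
\partial_{y'}=V_2,\qquad \partial_{\theta'}=V_1-(Q-Q_0)V_2 .
\]
Since $16$ divides $N/S$, the difference $\Phi_0\circ T-\Phi_0$ is an integer vector. For the same reason, on the \emph{plateau} $1/4\le\sigma\le3/4$ the function $\zeta=Q\eta$ differs from $y'+\xi x'$ by an integer. In the coordinates $(\theta',\zeta)$ of the plateau, $V_1=\partial_{\theta'}$ and $V_2=\partial_\zeta$.

In the original coordinates, with primes on $A$ and $Q$ denoting $\theta$-derivatives,
\[
V_1=\frac1N\Big(\partial_\theta+\frac{A'}A\frac{\sin2\pi y}{2\pi}\partial_y\Big),\qquad
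V_2=\Gamma\partial_y+\frac{V_1}Q,
\]
where $\Gamma=(A\cos^2\pi y+A^{-1}\sin^2\pi y)/Q$. So $\partial_{x'}$ and $\partial_{y'}$ are tame fields of norm $O(1/\ell)$. This gives the bounds in b) for $\Phi_0^{-1}$.

The entries of $D\Phi_0$ are polynomials in $1/\Gamma\le Q_0^2$ and in functions which are $\Ot(B^{C_0})$ in $(\sigma,y)$. A computation gives
\[
V_1\log\Gamma=\frac1N\Big(\frac{A'}A\cos2\pi y-\frac{Q'}Q\Big),\qquad
V_2\log\Gamma=\partial_y\Gamma+\frac1QV_1\log\Gamma .
\]
Hence $D\Phi_0\circ\Phi_0^{-1}=\Ot(B^{C_0})$. Moreover, up to powers of $\ell$, each application of $V_1$ to $D\Phi_0$, or to a tame function of $(\sigma,y)$, gains a factor $S/N$. Each application of $V_1$ to a tame function of $(x,y)$ gains a factor $K/N$.

We now insert the letters. The letter of the slot, acting on $\mathbb A'$, is $\exp(Y)$, where the components of $Y$ in the coordinates $(\theta',\zeta)$ are bounded and depend only on $\zeta$. Choose a smooth staircase $\psi$ with $\psi(0)=0$ and $\psi(\zeta+Q)=\psi(\zeta)+1$, which is locally constant at distance more than $1$ from $Q\Z$. Choose a step $\chi_3$ which rises from $0$ to $1$ inside $(0.45,0.55)$. On the plateau of the $i$-th slot put
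\[
\Psi(\omega)=\exp\big(\beta(\omega)Y\big)(\omega),\qquad
\beta(\theta',\zeta)=\chi_3\Big(\frac SN\big(\theta'+\psi(\zeta)\big)-i\Big).
\]
Extend $\Psi$ by $\id$ before the plateau and by $s_i$ after it. It is well defined on $\mathbb A'$, and it is a diffeomorphism because $d\beta=\Ot(S/N)$ in the coordinates $(\theta',\zeta)$. On the slot define
\[
G=\Phi_0^{-1}\Psi\Theta\Psi^{-1}\Phi_0,\qquad \Phi=F_i^{-1}\Psi^{-1}\Phi_0,
\]
using the lifts of the letters given by their flows. These formulas match at the boundaries of the slots, where $G=\exp(V_2)$. The map $G$ commutes with $T$, and $\Phi G=\Theta\Phi$. Every orbit crosses every slot, so $\Phi$ is a diffeomorphism. Since $F_{i+S}=F_i\circ W$, the map $\Phi T^{-1}\Phi^{-1}$ is a lift of $W$. The derivatives of $\Psi$ and $F_i$ are tame and bounded, with bounded inverses, and b) follows.

Let $V$ be the field $V_2$ for $\xi=0$. Then $V_2-V=\Ot(K/Q_0)$, with support in $1/8\le\sigma\le7/8$. Also
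\[
\Theta^{-1}\Psi\Theta\Psi^{-1}(\Psi\omega)=\exp\big((\beta(\Theta\omega)-\beta(\omega))Y\big)(\Psi\omega).
\]
The time in this flow is $\Ot(S/N)$. It vanishes unless $\chi_2=1$ and $\zeta$ is at bounded distance from $Q\Z$. In that region $|y|\le C/\ell$ and $\zeta$ is a tame function of $y$. This proves a).

For c), split $\chi_0v$ by a $1/S$-periodic partition of unity into pieces supported in the enlarged slots. The $i$-th piece contributes $F_i^*$ of the periodization of its image under $\Psi^{-1}\Phi_0$. Split this piece further into a part supported in the plateau and two parts supported in $\sigma<0.3$ and in $\sigma>0.7$.

We use the following fact. If the $n$-th derivative of a function along a circle action is $\Ot(B^{C_0-n})$ for every fixed $n$, then the function differs negligibly from its average.

On the two outer parts $A=1$, so $\partial_{\theta'}$ and $\partial_{y'}$ are both $\Ot(B^{-1})$ in the original coordinates. The periodization of the image under $\Phi_0$ is therefore constant, up to a negligible term. Its pull-back by $\Psi=\id$ or $\Psi=s_i$ depends only on $y'+\xi x'$.

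On the plateau, $V_1$ generates the circle action on $\mathbb A'/\Theta$ which preserves $y'+\xi x'$. Each derivative along $V_1$ gains at least $B^{-1}$. This remains true after pulling back by $\Psi$, which depends on $\theta'$ only through $\beta$. We define $e_i$ as the sum of these averages, and c) follows.

In case d), the averages are integrals along the lines of $V_1$, that is, with $\eta$ fixed. On the outer parts we use here that $d\theta'dy'=NQ\,d\theta\,d\eta$. Along these lines the phase $\kappa\theta$ has derivative $\kappa/N$. Each derivative of the amplitude gains $\ell^CS/N$. On the plateau, the change of the phase caused by $\Psi$ can be included in the amplitude, because $|\kappa|/N\le1$. Repeated integration by parts gains a factor $\ell^C/B$ each time. This proves d).
\end{proof}

\section{A word which describes its own diffeomorphism}\label{sec:self}

We now choose $\bw$ so that $W\approx g$. The word will be a program $\mathbf u$, encoded twice with the substitution $\cC^k$. Two encodings are needed because the errors created while one of them is being written can only be corrected by the other.

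Call $\cC^k(\id)$, with $\id$ permanent, the \emph{filler}. Let $n_0$ be its length, and fix a multiple $B_*$ of $n_0$ in $[B,2B]$. Put $L=B^4$ and
\[
n_5=L,\quad n_4=L^2,\quad n_3=B^2n_4,\quad n_2=B_*n_3,\quad n_1=S=B_*n_2 .
\]
The index of a slot has digits $(i_5,i_4,i_3,i_2,i_1)$, with ranges $L,L,B^2,B_*,B_*$. The $B_*$ slots which share their first four digits form a \emph{cell}.

Let $\mathcal D$ consist of $0$ and of the numbers $2^j$ and $2^jn_2$ which do not exceed $BS$.

\begin{lemma}\label{carrier}
There is an integer $a\in[K/4,K/2]$ such that, for every $d\in\mathcal D$, the number $b=a+d$ is good, and $\operatorname{dist}(nb,K\Z)\ge2BS$ for all $n\in\cS\setminus K\Z$.
\end{lemma}

\begin{proof}
Choose $a$ at random, and fix $d$ and $n\notin K\Z$. Since $K$ is prime, the residue $\kappa_0\in[0,K)$ of $nb$ is an injective function of $a$. So the distance condition fails with probability $O(BS/K)$. For given $|m|,|m'|\le D+1$, the number $\kappa_0+m'K+j_0m$ has a factor in common with $q$ with probability $O(\exp(-\ell^{1/3}))$. There are only $\exp(O((\log\ell)^3))$ such conditions. The values $n\in K\Z$ are covered by the fact that $0$ is good.
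\end{proof}

A \emph{gate} is one of the following letters, with $0\le j\le\ell^2$: a $\theta$-translation by $\pm2^{-j}$, or a flow for time $\pm2^{-j}$ of the real or imaginary part of $H$, of $E_0$, or of $E_{(a+d)/K}$ with $d\in\mathcal D$. There are at most $\ell^C$ gates. By binary expansion, gates realize these flows for all times in $[-1,1]$.

Given a set $\mathcal A$ of $B^{o(1)}$ letters, we form its \emph{template}, a word of length $B_*$. Its middle half contains one block $\cC^k(s)$ for each $s\in\mathcal A$, with $s$ conditional, and the conditional labels in this block are marked with $s$. We add $n_0-1$ copies of each block, with marks which will never be used, so that the total length is divisible by $n_0$. The rest of the template consists of fillers. Labels with different marks are considered different. To \emph{execute} $s$, we evaluate its block in the state on and the other blocks in the state off. To execute the identity, we evaluate all the blocks in the state off.

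A \emph{program} $\mathbf u$ is a word of length $n_3$ in gates and identities. Execute each of its letters by the template of the set of gates. Then execute each of the resulting $n_2$ letters by the template of the set of letters which occur in the first template. This gives a word $\bw$ of length $S$. The digit $i_2$ determines the label of a cell, and the digit $i_1$ determines the label of a slot.

Fix a function $\beta$ supported in $[0.05,0.95]$ and equal to $1$ on $[0.1,0.9]$. For a set $I$ of values of the $j$-th digit, the \emph{mask} $\fm_{j,I}(\theta)$ is the sum of the functions $\beta(n_j\theta-i)$ over the integers $i$ whose residue, modulo the range of that digit, lies in $I$.

\begin{definition}
A function is \emph{$1$-regular} if on every slot, enlarged on both sides by $0.02/S$, it has the form
\[
U_\lambda(n_2\theta,\ \sigma,\ a\theta,\ y).
\]
Here $\lambda$ is the label of the slot, and $U_\lambda$ is a tame function which depends only on $\lambda$ and is $1$-periodic in its last two variables. A function is \emph{$2$-regular} if on every cell, enlarged by the same amount, it has the form $U_\lambda(n_3\theta,\sigma,a\theta,y)$. Now $\lambda$ is the label of the cell, and $\sigma$ is $S\theta$ measured from the beginning of the cell.
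\end{definition}

Slot fields are both $1$-regular and $2$-regular. So are the masks $\fm_{j,I}$ with $j\ge3$, and the masks with $j\le2$ for which $I$ is the set of positions of one label. A map $\id+\Ot(1)$ displaces $\theta$ by $\Ot(1/K)$, which is far smaller than the margins. Hence (T1) and (T2) hold for $j$-regular maps, on applying them in the four variables above for each label separately.

\begin{proposition}\label{self}
There is a program $\mathbf u$, consisting of identities in its first quarter, such that the prefixes of $\bw$ are tame and $W\approx g$. Moreover, each prefix of $\mathbf u$ is $\approx\Lambda$, where $\Lambda$ is a $\theta$-translation composed with $\id+u$, and $u$ is $j$-regular for some $j\in\{1,2\}$. If the next gate has twist $(a+d)/K$, then $e^{2\pi id\theta}$ is $j$-regular for the same $j$, and $d\le\ell^CS$.
\end{proposition}

\begin{proof}
\emph{Step 1: fields with few frequencies.} Call a function of $\theta$ \emph{slow} if it is tame in $n_2\theta$. Call it \emph{periodic} if it is tame in $S\theta$ and has period $1/n_2$. By (T3), the relevant $\theta$-frequencies of a slow function are sums of $O(\ell)$ numbers $2^j\le\ell^Cn_2$. Those of a periodic function are sums of $O(\ell)$ numbers $2^jn_2\le\ell^CS$. Each $d\in\mathcal D$ is the difference of the frequencies $a+d$ and $a$ of two gates. So Lemmas~\ref{tree} and~\ref{modes} realize the flow of each such mode by a short word of gates.

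In this way the flow of a slot field with bounded first derivative is realized by a short word. If a slow or periodic function $f$ has $n$ relevant frequencies, the flow of $f\partial_y$ is realized by $nB^{o(1)}$ gates, since its modes commute. We take these modes in increasing order of frequency, so that the partial sums are tame by the logarithmic bound for the Dirichlet kernel.

For slow functions, the prefixes of these words have the form $\id+u$ with $u$ tame in $(n_2\theta,a\theta,y)$, so $u$ is $1$-regular. For periodic functions and slot fields, $u$ is $2$-regular. In both cases the gates satisfy the last assertion of the proposition. The masks of the digits $1,2,3$, and the masks $\fm_{5,I}$ for a residue class $I$ modulo $B$, are realized in this way by at most $B^{2+o(1)}$ gates.

Products of functions can also be formed, because
\begin{equation}\label{prod}
\lb\lb f\partial_y,E_0\rb,\lb f'\partial_y,\overline{E_0}\rb\rb=2ff'\partial_y .
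\end{equation}
For $j=4,5$, the mask $\fm_{j,\{0\}}$ is the product of the four slow functions
\[
\sum_n\beta(n_j\theta-nB),\qquad \sum_n\beta\big(B^{-i}n_j\theta+\tfrac12-nB\big)\quad(i=1,2,3).
\]
Each of them has $B^{1+o(1)}$ relevant frequencies. So $\exp(t\fm_{j,\{0\}}\partial_y)$ is realized by a word $\mathbf b_{j,t}$ of $B^{1+o(1)}$ gates, with $1$-regular prefixes.

\emph{Step 2: the form of the program.} We use three subsets of $[0,L)$, called \emph{tables}. They are $I_0=[L/4,3L/4)$, $I_2=\{L/2\}$, and a subset $I_1\subset I_0$ which will be chosen last. An \emph{instruction} is either a gate or a \emph{call} $(j,\iota,t)$, where $j\in\{4,5\}$, $\iota\in\{0,1,2\}$ and $t=\pm2^{-i}$ with $0\le i\le\ell^2$. Number the instructions by distinct residues modulo $B$.

The letters of $\mathbf u$ are indexed by $(i_5,i_4,i_3)$. They are identities unless $i_5\in I_1$, and in that case the residue of $i_5$ determines an instruction.
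\begin{itemize}
\item If the instruction is a gate, this gate is placed at $i_4\in I_2$, $i_3=B^2/2$.
\item If it is a call $(j,\iota,t)$, the word $\mathbf b_{j,t}$ is placed in the middle half of the range of $i_3$, for each $i_4\in I_\iota$. At a fixed later position of that middle half, the $\theta$-translation by $-1/n_j$ is placed, for each $i_4\in I_0$.
\end{itemize}
All other letters are identities. A call, preceded by the $\theta$-translation by $-L/(4n_j)$ and followed by the one by $3L/(4n_j)$, realizes $\exp(t\fm_{j,I_\iota}\partial_y)$. So the flow of each table mask, for any time in $[-1,1]$, is realized by at most $\ell^C$ instructions. \emph{These instructions do not depend on $I_1$.} Up to $\theta$-translations, the corresponding prefixes of gates are $1$-regular.

\emph{Step 3: the form of $g$.} Each map $G_s$ is $\approx$ a product of at most $k$ flows of slot fields $X=\Ot(B^{-1})$ supported in $0.1\le\sigma\le0.9$. Indeed, composing $G_s$ with the inverse of $\exp(G_s-\id)$ gives $\id+\Ot(B^{-2})$, and we iterate.

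The set of slots carrying a given letter $s\ne\id$ is a disjoint union of $B^{o(1)}$ sets. Each of them is defined by at most six conditions: a label for $i_1$; a label for $i_2$; a subset of the middle half for $i_3$; a table for $i_4$; a residue of $i_5$ modulo $B$; and $i_5\in I_1$. Let $\fm$ be the product of the corresponding masks. A condition on a higher digit occurs only together with a condition which confines the next lower digit to its middle half. Hence $\fm$ equals the indicator of the set on the part $0.1\le\sigma\le0.9$ of every slot. Therefore
\begin{equation}\label{formula}
g\approx\exp(V)\circ\prod\exp(\fm X),
\end{equation}
with $B^{o(1)}$ factors. The list of factors, with the table masks regarded as symbols, does not depend on $I_1$.

By \eqref{prod}, $\fm\partial_y$ is the root of a tree of bounded depth in the masks and $E_0$. Since $\fm$ is constant on each slot's part of the support of $X$, we have $[\fm\partial_y,X']=\fm\,\partial_yX'$ for every field $X'$ supported in the same annuli. This gives $\fm X$ when $X$ has zero mean in $y$. If $X$ does not depend on $y$, we use in addition
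\[
\lb\overline{E_0},e^{2\pi iy}\fm X\rb=\fm(X_x\partial_x+2X_y\partial_y).
\]
Thus each $\fm X$ is the root of a tree whose leaves are slot fields and fields $f\partial_y$, with $f$ one of the masks. All its nodes are both $1$-regular and $2$-regular.

\emph{Step 4: the choice of $I_1$.} By Lemma~\ref{tree} and Steps 1 and 2, the right side of \eqref{formula} is realized by a list of $B^{2+o(1)}$ instructions which does not depend on $I_1$. Let $\rho_0,\rho_1,\dots\in[0,B)$ be the numbers of these instructions, in order of execution. Put
\[
I_1=\{L/4+nB+\rho_n:\ n=0,1,\dots\}.
\]
Since $B^{3+o(1)}<L/2$, this set is contained in $I_0$. The resulting program executes precisely this list, so its value is $\approx g$.

A prefix of $\mathbf u$ is $\approx$ a composition of four maps: the product of the finished factors of \eqref{formula}, a partial flow of the current factor, the map $J$ of Lemma~\ref{tree}, and a prefix of the word for one leaf. The first three are both $1$-regular and $2$-regular. The last is, up to a $\theta$-translation, regular of one of the two kinds. All four are tame diffeomorphisms. Finally, by Proposition~\ref{code}, each prefix of $\bw$ is $\approx$ a sparse map composed with a prefix of $\mathbf u$. So it is tame, and $W\approx g$.
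\end{proof}

From now on $g$, $\Phi$ and $\cL$ refer to this word.

\begin{proposition}\label{square}
If $v=\Ot(B^{C_0})$, then $\cL^2v$ is negligible.
\end{proposition}

\begin{proof}
We first show that $\cL v$ is negligible when $v$ is $j$-regular and does not involve the variable $a\theta$. Recall from Proposition~\ref{map}~c) that $\cL v$ is, up to a negligible term, the error of the word $s_{5S/4-1}\cdots s_0$ with errors $e_i$.

Suppose that $j=1$. Then $e_i$ is determined by the label and the state of the slot, and by the slow functions $\chi_0(\theta)$ and $U_\lambda(n_2\theta,\cdot)$. So it is the value at $t=i$ of a smooth function of $t$, each of whose derivatives gains a factor $\ell^C/B_*$. For a permanent label this function does not depend on the block, and it is $0$-sparse because the twist is $0$ or $1$. For a conditional label it is $b$-sparse, for the appropriate $b$. It vanishes near both ends. Hence Corollary~\ref{slow} applies to the second encoding.

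Suppose that $j=2$, and regard each cell as one letter. Its error is a linear function of the restriction of $\chi_0v$ to the enlarged cell, and this function depends only on the letter executed by the cell. By Proposition~\ref{code}~a), the error is $b$-sparse when that letter has twist in $\Xi_b$. In particular it is $0$-sparse for permanent labels. For a fixed label and state, it depends smoothly on the index of the cell, and each derivative gains $\ell^C/B_*$. Hence Corollary~\ref{slow} applies to the first encoding.

Now let $v$ be arbitrary. It suffices to show that $\cL$ maps each term $F_i^*e_i$ of $\cL v$ to a negligible field. We have $F_i\approx P\circ\Lambda$, where $\Lambda$ is as in Proposition~\ref{self} and $P$ is $b$-sparse. Here $b=a+d$ corresponds to the gate being executed, and we take $d=0$ if that gate has twist $0$ or is the identity. For $i\ge S$ this holds with $\Lambda=g$, because the first quarter of the program is idle.

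The field $P^*e_i$ is $b$-sparse. So it suffices to consider $\Lambda^*(c\,e^{2\pi i(\kappa\theta+my)})$, where $c$ is a constant vector, $(\kappa,m)\in\Omega_b$, and $|\kappa|/K,|m|\le\ell^C$. This field is $e^{2\pi i\kappa\theta}$ times a $j$-regular field. Expanding the latter in the variable $a\theta$, we obtain a sum of terms
\[
e^{2\pi i(\kappa+na)\theta}U_n,\qquad |n|\le\ell^C,
\]
where $U_n$ is $j$-regular and does not involve $a\theta$.

Write $\kappa+na=(\kappa+nb)-nd$. The number $\kappa+nb$ belongs to $b\cS+K\Z$. By Lemma~\ref{carrier}, it is either zero or at least $2BS$ in absolute value. In the first case the term is $e^{-2\pi ind\theta}U_n$, which is $j$-regular and does not involve $a\theta$, so the first part of the proof applies. In the second case $|\kappa+na|\ge BS$, and Proposition~\ref{map}~d) applies.
\end{proof}

\section{Renormalization and periodic points}\label{sec:ren}

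We can now pass from the linear statement to an open set of diffeomorphisms. From now on the norms $\|\cdot\|_\rho$ are taken with
\[
r=\lceil\ell\rceil,\qquad \rho=\ell^{-C_1},\qquad \rho'=\rho\,\ell^{1/2}.
\]
The constant $C_1$ is chosen large compared with the constants in the tame bounds for $g$, $W$, $\chi$, $D\Phi^{-1}$, $D\Phi\circ\Phi^{-1}$ and the difference between $W$ and $g$. We write $g_v=g\circ(\id+v)$.

\begin{lemma}\label{ren}
There is an absolute constant $C_2$ such that every $g_v$ with $\|v\|_\rho\le B^{-C_2}$ has a renormalization $\cR(g_v)=W\circ(\id+v')$ of class $C^r$, with the following properties.
\begin{enumerate}
\item[a)] $\|v'\|_{\rho'/C}\le B^{C_0}\|v\|_\rho$.
\item[b)] $\|v'-\cL v\|_\infty\le B^{C_0}\|v\|_\rho^2$.
\item[c)] If $g_v$ has a periodic point, then $\cR(g_v)$ has a periodic point of strictly smaller period.
\end{enumerate}
\end{lemma}

\begin{proof}
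Let $G_1=\Phi\circ G\circ(\id+\chi v)\circ\Phi^{-1}$, and write $G_1=\Theta\circ(\id+u)$. We work over $-1\le\theta\le3$. By Proposition~\ref{map}~b) and \eqref{comp},
\[
\|(\chi v)\circ\Phi^{-1}\|_{\rho'}\le C\|v\|_\rho,
\]
since $C\rho'/\ell+\ell^C\rho'^2\le\rho$. This is the only place where the contraction of $\Phi^{-1}$ is used.

The curve $\omega(t)=\Phi(z+t\chi v(z))$ solves $\dot\omega=(D\Phi\circ\Phi^{-1})(\omega)\,\chi v(z)$. Applying \eqref{comp} to this equation, we get
\[
\|u\|_{\rho'}\le B^{C_0}\|v\|_\rho,\qquad \|u-\Phi_*(\chi v)\|_\infty\le B^{C_0}\|v\|_\rho^2 .
\]

An orbit of $\Theta$ crosses the region in at most $4NQ_0\le B^{C_0}$ steps. Define $\Pi=G_1^n\Theta^{-n}$ for $n$ large. This does not depend on $n$, because $u$ vanishes far to the left, and $\Pi\Theta=G_1\Pi$. If $C_2$ is large, \eqref{comp} gives
\[
\|\Pi^{\pm1}-\id\|_{\rho'/4}\le B^{C_0}\|v\|_\rho,\qquad
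\Pi-\id=\sum_{n\ge1}(\Theta^{-n})^*\Phi_*(\chi v)+O(B^{C_0}\|v\|_\rho^2).
\]

Let $\widetilde W=\Phi T^{-1}\Phi^{-1}$. Over $\theta\ge1/8$ the map $G_1$ represents the lift $G_v$ of $g_v$, which commutes with $T$. So, over $3/2\le\theta\le2$, the map $\Pi^{-1}\widetilde W\Pi$ commutes with $\Theta$. It therefore induces a diffeomorphism $\cR(g_v)$ of $\mathbb A'/\Theta=\T^2$.

Since $W$ is tame, a) follows from \eqref{comp}. To first order, $v'$ is $(\Pi-\id)-\widetilde W^*(\Pi-\id)$. Moreover
\[
\Phi_*(\chi v)-\widetilde W^*\Phi_*(\chi v)=\Phi_*(\chi_0v),
\]
and $\chi_0$ vanishes for $\theta\ge9/8$. This gives b).

The estimates also show that every orbit of $G_v$ runs from $\theta=-\infty$ to $\theta=+\infty$, in steps smaller than $1/2$. Thus $\Pi^{-1}\Phi$ identifies the space of orbits of $G_v$ with $\T^2$, and $\cR(g_v)$ is the action of $T^{-1}$ on this space. A point of period $n$ of $g_v$ lifts to a point $z$ with $G_v^nz=T^pz$, where $1\le p<n$. The orbit of $z$ is then fixed by $\cR(g_v)^p$. This proves c).
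\end{proof}

\begin{theorem}\label{main}
There are a finite $r$ and a nonempty open set $\mathcal U\subset\mathrm{Diff}^r(\T^2)$, consisting of diffeomorphisms isotopic to the identity, such that no element of $\mathcal U$ has a periodic point.
\end{theorem}

\begin{proof}
We need two remarks. First, the Landau--Kolmogorov inequality bounds the intermediate derivatives of a function $u$ in terms of $\|u\|_\infty$ and $\|D^ru\|_\infty$. In our norms it costs a factor $C_0^r\le B^{C_0}$, and it gives
\begin{equation}\label{interp}
\|u\|_\rho\le B^{C_0}\Big(\|u\|_\infty+(C\ell^{-1/2})^r\|u\|_{\rho'/C}\Big).
\end{equation}
The factor $(C\ell^{-1/2})^r$ is smaller than every power of $B$.

Second, suppose that $\|v\|_\rho\le1$, and truncate the Fourier series of $v$ at the frequency $r\ell/\rho$. The truncation is $\Ot(B^{C_0})$, and the remainder has sup norm at most $B^{-k}$. The operator $\cL$ has norm at most $B^{C_0}$ for the sup norm. So Proposition~\ref{square} yields
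\begin{equation}\label{nil}
\|\cL^2v\|_\infty\le B^{C_0-k}\|v\|_\rho .
\end{equation}

Put $\varepsilon=B^{-k/2}$ and let $\mathcal U=\{g_v:\|v\|_\rho<\varepsilon\}$. Take $g_v\in\mathcal U$. If $k$ is large, Lemma~\ref{ren} can be applied twice. Since $W\approx g$, we can write $\cR(g_v)=g_{v_1}$ and $\cR(g_{v_1})=g_{v_2}$, where
\begin{gather*}
\|v_1\|_\rho\le B^{C_0}\varepsilon,\qquad \|v_2\|_{\rho'/C}\le B^{C_0}\varepsilon,\\
\|v_1-\cL v\|_\infty+\|v_2-\cL v_1\|_\infty\le B^{C_0-k}.
\end{gather*}
By \eqref{nil} we get $\|v_2\|_\infty\le B^{C_0-k}$. Then \eqref{interp} gives $\|v_2\|_\rho\le B^{C_0-k}$.

The constant $C_0$ does not depend on $k$. So we may fix $k$ large, and then $B$ large, in such a way that $B^{C_0-k}<\varepsilon$. Then $\cR^2(\mathcal U)\subset\mathcal U$.

Suppose that some element of $\mathcal U$ has a periodic point. Choose an element and a periodic point for which the period is least. Applying Lemma~\ref{ren}~c) twice gives an element of $\mathcal U$ with a point of smaller period. This is a contradiction.
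\end{proof}

\section{Applications}\label{sec:app}

In this section $r$ and $\mathcal U$ are those of Theorem~\ref{main}. Recall that the \emph{general density theorem} asserts that, generically, periodic points are dense in the nonwandering set.

\begin{corollary}
For every $s$ with $r\le s\le\infty$, the $C^s$ closing lemma and the $C^s$ general density theorem are false for diffeomorphisms of $\T^2$. There are real-analytic counterexamples.
\end{corollary}

\begin{proof}
Real-analytic diffeomorphisms are dense in $\mathrm{Diff}^r(\T^2)$. So $\mathcal U\cap\mathrm{Diff}^s(\T^2)$ is a nonempty open set which contains analytic maps. Each of its elements has a minimal set, and hence recurrent points, but no periodic point.
\end{proof}

The next results concern isolated invariant sets. They show that, beyond flows on surfaces, aperiodicity can be preserved by all small smooth continuations.

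\begin{corollary}
Every manifold of dimension $n\ge3$ has a $C^\infty$ diffeomorphism with an attracting two-torus whose continuations, under all sufficiently $C^r$-small perturbations, contain no periodic point. In particular, the $C^\infty$ closing lemma is false on every closed manifold of dimension at least three.
\end{corollary}

\begin{proof}
Embed $\T^2\times\R^{n-2}$ in a coordinate ball, and take a smooth $f\in\mathcal U$. Since $f$ is isotopic to the identity, the map $(z,w)\mapsto(f(z),\delta w)$ extends from a neighborhood of $\T^2\times\{0\}$ to a compactly supported diffeomorphism. For small $\delta>0$ the torus is $r$-normally hyperbolic.

By Theorem~\ref{hps}, the maximal invariant set of a small perturbation in a fixed isolating neighborhood is a torus. The dynamics on this torus is conjugate to an element of $\mathcal U$. We may take the neighborhood to be positively invariant for all small perturbations, so no periodic orbit meets it. Hence no recurrent point of the original torus can be closed.
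\end{proof}

\begin{corollary}
The three-torus carries a nonempty $C^r$-open set of vector fields without zeros and without closed orbits. Every manifold of dimension at least four carries a smooth flow with an attracting three-torus whose $C^{r+1}$-small continuations contain neither zeros nor closed orbits.
\end{corollary}

\begin{proof}
The suspension of a smooth element of $\mathcal U$ is a flow on $\T^3$. Every sufficiently $C^r$-close vector field has a global cross-section with return map in $\mathcal U$. For the second assertion, embed $\T^3\times\R^{n-3}$ in a coordinate ball, add a strong normal contraction, and apply Theorem~\ref{hps} in class $C^{r+1}$.
\end{proof}

\begin{remark}
By Pugh's theorem \cite{Pugh}, the set $\mathcal U$ has empty interior in the $C^1$ topology. By \cite{CPZ}, no smooth element of $\mathcal U$ preserves a smooth area form. In the proof, area is distorted essentially by the maps $h_\mu$ of Lemma~\ref{flip}, since $\langle h^*c\rangle=c$ for every area-preserving $h$ isotopic to the identity.

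The value of $r$ given by the proof is large, and we have not estimated it. The argument does not decide the case $r=2$, the case of diffeomorphisms of other surfaces, or the closing lemma for flows on surfaces.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AsaokaIrie} M. Asaoka and K. Irie, \emph{A $C^\infty$ closing lemma for Hamiltonian diffeomorphisms of closed surfaces}, Geom. Funct. Anal. 26 (2016), 1245--1254.

\bibitem{Barge} H. Barge, \emph{Regular blocks and Conley index of isolated invariant continua in surfaces}, arXiv:1802.05578.

\bibitem{BGH} P. Berger, N. Gourmelon and M. Helfter, \emph{Every diffeomorphism is a total renormalization of a close to identity map}, arXiv:2210.09064.

\bibitem{CPZ} D. Cristofaro-Gardiner, R. Prasad and B. Zhang, \emph{Periodic Floer homology and the smooth closing lemma for area-preserving surface diffeomorphisms}, arXiv:2110.02925.

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012), 731--764.

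\bibitem{EH} O. Edtmair and M. Hutchings, \emph{PFH spectral invariants and $C^\infty$ closing lemmas}, arXiv:2110.02463.

\bibitem{Gacs} P. G\'acs, \emph{Reliable cellular automata with self-organization}, J. Stat. Phys. 103 (2001), 45--267.

\bibitem{GanShi} S. Gan and Y. Shi, \emph{$C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle}, Adv. Math. 407 (2022), 108553.

\bibitem{Gutierrez} C. Guti\'errez, \emph{A counter-example to a $C^2$ closing lemma}, Ergodic Theory Dynam. Systems 7 (1987), 509--530.

\bibitem{Herman} M. Herman, \emph{Exemples de flots hamiltoniens dont aucune perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert de surfaces d'\'energies}, C. R. Acad. Sci. Paris S\'er. I 312 (1991), 989--994.

\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KV} K. Khodjasteh and L. Viola, \emph{Dynamically error-corrected gates for universal quantum computation}, Phys. Rev. Lett. 102 (2009), 080501.

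\bibitem{Pugh} C. Pugh, \emph{The closing lemma} and \emph{An improved closing lemma and a general density theorem}, Amer. J. Math. 89 (1967), 956--1009 and 1010--1021.

\bibitem{Smale} S. Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer 20 (1998), no. 2, 7--15.

\bibitem{Suzuki} M. Suzuki, \emph{Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations}, Phys. Lett. A 146 (1990), 319--323.

\bibitem{Turaev} D. Turaev, \emph{Maps close to identity and universal maps in the Newhouse domain}, Comm. Math. Phys. 335 (2015), 1235--1277.

\bibitem{ViolaKnill} L. Viola and E. Knill, \emph{Robust dynamical decoupling of quantum systems with bounded controls}, Phys. Rev. Lett. 90 (2003), 037901.

\end{thebibliography}

\end{document}
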